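\documentclass[12pt]{article}
\usepackage{amsmath,amsfonts,amssymb}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{defn}[theo]{Definition}

\newcommand{\R}{\mathbb{R}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\ala}{\mathbf{a}}
\newcommand{\alc}{\mathbf{c}}
\newcommand{\alh}{\mathbf{h}}
\newcommand{\alm}{\mathbf{m}}
\newcommand{\aln}{\mathbf{n}}
\newcommand{\alv}{\mathbf{v}}
\newcommand{\alw}{\mathbf{w}}
\newcommand{\jj}{\mathbf{j}}
\newcommand{\Ad}{\mathrm{Ad}}
\newcommand{\ad}{\mathrm{ad}}

\title{The $L^p$ type of sub-Laplacians on solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Using doubling chains of sets, we obtain a differentiable $L^1$ functional
calculus for every sub-Laplacian on a class of solvable Lie groups containing
the metabelian and the negatively curved ones. Outside this class we construct
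Laplacians of holomorphic $L^p$ type which disprove a conjecture of Ludwig and
M\"uller, and show that the group alone does not determine the type.
\end{abstract}

\section{Differentiable and holomorphic calculus}

\begin{defn}
Let $G$ be a connected Lie group with left Haar measure, and let
$X_1,\dots,X_l$ be right-invariant vector fields generating its Lie algebra
$\g$. The self-adjoint operator $L=-\sum X_b^2$ is a \emph{sub-Laplacian}. It is
a \emph{Laplacian} if the $X_b$ form a basis of $\g$. Let $1\le p<\infty$.
\begin{itemize}
\item $L$ has a \emph{differentiable $L^p$ calculus} if, for some $s$, the
operator $F(L)$ is bounded on $L^p$ for all $F\in C_c^s(\R)$.
\item $L$ is of \emph{holomorphic $L^p$ type} if there is a disc, centred at a
non-isolated point of the $L^2$ spectrum, with the following property. Whenever
$F\in C_0(\R)$ and $F(L)$ is bounded on $L^p$, some holomorphic function on the
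disc agrees with $F$ on the part of the spectrum lying in the disc.
\end{itemize}
The two properties exclude each other.
\end{defn}

Let $\g$ be solvable, with Cartan subalgebra $\alh$. Grouping the complex root
spaces according to real parts gives
$\g=\bigoplus_{\alpha\in\alh^*}\g_\alpha$, with
$[\g_\alpha,\g_\beta]\subset\g_{\alpha+\beta}$. By a {\it root} we mean a
nonzero $\alpha$ with $\g_\alpha\ne0$. Consider the condition
\begin{equation}\tag{R}
[\g_\alpha,\g_\beta]=0\quad\text{for all roots $\alpha,\beta$ that are not
positive multiples of each other.}
\end{equation}

\begin{theo}\label{main}
Let $G$ be a connected solvable Lie group satisfying {\rm (R)}, and let $L$ be
any sub-Laplacian on $G$. Then $L$ has a differentiable $L^p$ calculus for all
$p\ge1$. Moreover there is $s$ such that, if $F\in C^s(\R)$ and
\begin{equation}\label{mihlin}
\sup_{\xi\ge0}\,(1+\xi)^k|F^{(k)}(\xi)|<\infty,\qquad 0\le k\le s,
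\end{equation}
then $F(L)$ is of weak type $(1,1)$ and bounded on $L^p$ for $1<p<\infty$.
\end{theo}

Condition (R) holds for metabelian groups, since $\g_\alpha\subset[\g,\g]$ for
every root. It holds for $\R\ltimes N$ with a contracting action, hence for all
homogeneous manifolds of negative curvature \cite{Hei} and all Iwasawa groups of
rank one. It is preserved by direct products.

We call $\ala\ltimes\aln$ a {\it diagonal algebra} if $\ala$ is abelian, $\aln$
is nilpotent, and $\aln$ is spanned by joint eigenvectors of $\ala$ with nonzero
real weights. These weights are then the roots.

\begin{theo}\label{holo}
Let $\g'$ be a diagonal algebra with two linearly independent roots
$\alpha,\beta$ such that $[\g'_\alpha,\g'_\beta]\ne0$. Let $G$ be a simply
connected solvable Lie group whose Lie algebra has $\g'\oplus\R$ as a quotient.
Then some Laplacian on $G$ is of holomorphic $L^p$ type for every $p\neq2$.
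\end{theo}

The two theorems together give a classification.

\begin{cor}
Let $G$ be simply connected with Lie algebra $\g'\oplus\R$, where $\g'$ is
diagonal and no root is a negative multiple of another. Let $p\ne2$. If
{\rm (R)} holds, every sub-Laplacian on $G$ has a differentiable $L^p$ calculus.
If {\rm (R)} fails, some Laplacian on $G$ is of holomorphic $L^p$ type.
\end{cor}

A point $\ell\in\g^*$ with stabilizer $\g(\ell)$ satisfies {\it Boidol's
condition} if it does not vanish on the last term of the descending central
series of $\g(\ell)+[\g,\g]$. Ludwig and M\"uller (\cite{LM}, see also
\cite{HLM}) conjectured that an exponential solvable group carries a
sub-Laplacian of holomorphic $L^p$ type if and only if some $\ell$ with a
{\it closed} coadjoint orbit satisfies Boidol's condition.

\begin{cor}\label{false}
The Ludwig--M\"uller conjecture is false. It fails for the group of real upper
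triangular $3\times3$ matrices with positive diagonal, and for the Iwasawa group
of every simple Lie group of real rank at least $3$. For $p\ne2$, each of these
Iwasawa groups carries both a Laplacian of holomorphic $L^p$ type and a
Laplacian with a differentiable $L^p$ calculus.
\end{cor}

{\bf Remark} On solvable groups of exponential growth, a differentiable calculus
was known for the distinguished Laplacian of an Iwasawa group \cite{H93,CGHM},
and for various operators which split along a semidirect product
\cite{H98,Mu,H00,HS,Gn,MOV}. To our knowledge, arbitrary sub-Laplacians had not
been treated even on metabelian groups or on Iwasawa groups of rank one. For
their special operators several of these papers give a better $s$, and some
allow a singularity at $0$. We attempt neither. The first solvable example of
holomorphic type is due to Christ and M\"uller \cite{CM}. The most general
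earlier result we know is that of \cite{HLM}: it requires a point satisfying
Boidol's condition whose orbit has closed restriction to the nilradical, and it
then applies to all sub-Laplacians at once.

The idea behind Theorem \ref{main} comes from Hebisch \cite{H18}. Over a ball of
radius $r$ in a quotient of polynomial growth, the conjugated metrics on the
normal subgroup differ by factors $e^{Cr}$, but they can be joined by a chain of
only $O(r)$ doubling steps. In \cite{H18} the resulting product sets replace
balls in the Calder\'on--Zygmund decomposition. We split a wave along such chains
and prove that each piece essentially stays in a polynomial enlargement of its
own set. A dyadic splitting on an abelian normal subgroup appears in \cite{H00}.
For Theorem \ref{holo} we follow the scheme of \cite{CM,LM,HLM}, which uses an
analytic family of representations and transference. The new point is that a
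central direction can create a potential well, which makes closedness of the
orbit unnecessary.

\medskip

{\bf Remark} We do not decide the ``if'' half of the conjecture. Also left open
are the Iwasawa groups of simple Lie groups of real rank two, and the groups in
which (R) fails only for roots that are negative multiples of each other.

\medskip

Write $\nabla=(X_1,\dots,X_l)$. Let $d$ be the control metric, $B(r)$ its ball at
$e$, and $p_t$ the heat kernel. The kernel of $F(L)$ is the $k$ with
$F(L)f=k*f$. We use the following standard facts \cite{Ro,VSC,Si}.
\begin{itemize}
\item[(a)] The operator $\cos(t\sqrt L)$ enlarges supports by at most $|t|$.
\item[(b)] For each right-invariant differential operator $D$ there are $q$ and
$C$ such that $\|Df\|_2\le C\|(1+L)^qf\|_2$.
\item[(c)] Balls of bounded radius are doubling. Also
$\|p_t\|_2\le C|B(\min(\sqrt t,1))|^{-1/2}$, and $\|X_bp_t\|_1\le Ct^{-1/2}$ for
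$t\le1$.
\end{itemize}

We say that {\it waves grow polynomially} if there is $\sigma$ such that for
every $h\in C_c^\infty(G)$
$$\|\cos(t\sqrt L)h\|_1\le C_h(1+|t|)^\sigma,\qquad t\in\R.$$
The passage from waves to multipliers follows the method of \cite{CGT}.

\begin{theo}\label{abstract}
If $G$ is amenable and waves grow polynomially, then the conclusions of Theorem
\ref{main} hold.
\end{theo}

{\it Proof}: Fix an even $\chi$ with $\hat\chi\in C_c^\infty(-1,1)$ and
$\chi\ne0$ on $[-2,2]$. For $\lambda\ge1$ let $h_\lambda$ be the kernel of
$\chi(\sqrt L/\lambda)$. It is supported in $B(1/\lambda)$. For large $q$, write
$(1+L/\lambda^2)^{-q}$ as an integral of heat operators. By (c) its kernel has
$L^2$ norm at most $C|B(1/\lambda)|^{-1/2}$. Hence for all $q$
$$\|(1+L/\lambda^2)^qh_\lambda\|_2\le C_q|B(1/\lambda)|^{-1/2}.$$
By (b), $h_\lambda$ is smooth and each of its $C^k$ norms grows at most
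polynomially in $\lambda$. We claim that for some $\sigma'$
$$\|\cos(t\sqrt L)h_\lambda\|_1\le C(1+\lambda|t|)^{\sigma'}.$$
For $|t|\le1$ this follows from (a), the Cauchy--Schwarz inequality and local
doubling. For $|t|\ge1$ it follows from the hypothesis. Indeed, by the
Banach--Steinhaus theorem, $C_h$ can be bounded by a $C^k$ norm of $h$ when $h$ is
supported in the closure of $B(1)$.

Let $s\ge\sigma'+3$, and let $\Phi\in C^s$ be even and supported in $[-2,2]$. The
kernel of $\Phi(\sqrt L/\lambda)$ is
$$k=\frac1{2\pi}\int\widehat{(\Phi/\chi)}(t)\,
\cos(t\sqrt L/\lambda)h_\lambda\,dt .$$
The integrand vanishes outside $B((1+|t|)/\lambda)$, so
\begin{equation}\label{weighted}
\int|k(x)|\,(1+\lambda d(x,e))\,dx\le C\|\Phi\|_{C^s}.
\end{equation}
This gives the differentiable calculus.

If $F$ satisfies \eqref{mihlin}, write
$F(\xi^2)=\sum_{n\ge0}\Phi_n(2^{-n}\xi)$, with $\Phi_n$ as above and bounded in
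$C^s$. Let $K_n(x,y)$ be the integral kernel of $\Phi_n(2^{-n}\sqrt L)$. Apply
\eqref{weighted} to $\Phi_n$ and to $\Phi_n(\xi)e^{\xi^2}$, and use the gradient
bound in (c) with $t=4^{-n}$. We get
\begin{gather*}
\int|K_n(x,y)|(1+2^nd(x,y))\,dx\le C,\\
\int|K_n(x,y)-K_n(x,z)|\,dx\le C2^nd(y,z).
\end{gather*}
On a space with the Calder\'on--Zygmund property, an $L^2$ bounded sum of
operators with such kernels is of weak type $(1,1)$ (\cite{HS}, Theorem 1.2).
Every connected amenable Lie group has this property (\cite{H18}, Theorem 1.2).
Interpolation and duality give the $L^p$ bounds.
$\diamond$

\section{Products of homogeneous groups}

We first estimate waves on groups given in an explicit form.

\begin{theo}\label{base}
Let $G=W\ltimes(N_1\times\dots\times N_m)$, where $W$ is a connected Lie group of
polynomial growth and the $N_i$ are simply connected nilpotent normal subgroups.
Assume that each $\aln_i$ has a $W$-invariant grading
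$\aln_i=\bigoplus_c\aln_{i,c}$ by real degrees $c\in[1,c_*]$. Let $\delta_a$ be
the automorphism equal to $e^{ca}$ on $\aln_{i,c}$. Assume that there are
continuous homomorphisms $a_i:W\to\R$ such that
$$\Theta_i(w)=\delta_{-a_i(w)}\Ad(w^{-1})|_{\aln_i}
\quad\text{satisfies}\quad\|\Theta_i(w)\|\le C(1+|w|)^C,$$
where $|w|$ is an invariant Riemannian distance from $e$. Then waves grow
polynomially for every sub-Laplacian on $G$.
\end{theo}

For $m=0$ this is (a) and the Cauchy--Schwarz inequality, so let $m\ge1$. The
proof rests on two lemmas.

Write $x=wn$ with $n=(n_1,\dots,n_m)$. The left Haar measure is $dw\,dn$. For
$Y\in\aln_i$ let $\tilde Yf(x)=\frac{d}{ds}f(x\exp sY)|_{s=0}$. These
left-invariant fields commute with the $X_b$ and with $\cos(t\sqrt L)$.

Let $Q_i=\sum_c c\dim\aln_{i,c}$. Fix a smooth function $\rho_i\ge1$ on $N_i$
which, outside a compact set, equals a homogeneous norm:
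$|\delta_an|=e^a|n|$ (see \cite{FS}, Chapter 1). For a multi-index
$\jj=(j_1,\dots,j_m)$ of nonnegative integers put
$$\Lambda_i(x)=\rho_i(\delta_{-j_i}n_i),\qquad
V=\exp\Bigl(\sum_iQ_ij_i\Bigr).$$
As $j_i$ increases, the sublevel sets of $\Lambda_i$ in $N_i$ run through a
doubling chain. The set of $n$ with $\max_i\Lambda_i\le R$ has measure at most
$CVR^{Q_1+\dots+Q_m}$.

\begin{lem}\label{pieces}
Fix $h\in C_c^\infty(G)$ and a positive integer $k$. For each $J\ge1$ we can write
$h=\sum_{\jj\in\{0,\dots,J\}^m}h_\jj$ with $h_\jj\in C_c^\infty(G)$, so that the
following holds with constants independent of $J$ and $\jj$.
\begin{itemize}
\item[\rm(i)] On the support of $h_\jj$ we have $|w|\le C$ and $\Lambda_i\le C$
for all $i$.
\item[\rm(ii)] $\|Dh_\jj\|_2\le C_DV^{-1/2}$ for every right-invariant
differential operator $D$.
\item[\rm(iii)] If $j_i<J$, then $h_\jj$ is the sum of a bounded number of terms
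$$\widetilde{(\delta_{j_i}Y_1)}\cdots\widetilde{(\delta_{j_i}Y_\nu)}\,g .$$
Here $g\in C_c^\infty(G)$ satisfies {\rm(ii)}, the $Y$'s belong to a fixed
homogeneous basis of $\aln_i$, and their degrees add up to at least $k$. The
length $\nu$ is bounded in terms of $G$ and $k$.
\end{itemize}
\end{lem}

{\it Proof}: For a compactly supported distribution $\psi$ on $N_i$, let
$\psi^{[j]}$ be its image under $\delta_j$, and put
$f\star\psi(x)=\int f(xv^{-1})\psi(v)\,dv$. This operation commutes with
right-invariant operators, and the operations for different $i$ commute with each
other. Moreover
\begin{equation}\label{move}
f\star(\tilde Y\psi)^{[j]}=\widetilde{(\delta_jY)}\,(f\star\psi^{[j]}).
\end{equation}
Use exponential coordinates on $N_i$. Choose $\varphi\in C_c^\infty(N_i)$ such
that $\int\varphi P=P(e)$ for all polynomials $P$ of ordinary degree less than
$k$. Let $\epsilon_e$ be the unit mass at $e$ and put
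$$\psi^i_0=\epsilon_e-\varphi,\qquad
\psi^i_j=(\varphi^{[-1]}-\varphi)^{[j]}\quad(0<j<J),\qquad
\psi^i_J=(\varphi^{[-1]})^{[J]}.$$
These add up to $\epsilon_e$. We define
$h_\jj=h\star\psi^1_{j_1}\star\dots\star\psi^m_{j_m}$. Then (i) is clear.

To get (ii), first convolve $Dh$ with the factors for which $j_i=0$. The result
is one of finitely many test functions. Each remaining factor has $L^2$ norm at
most $Ce^{-Q_ij_i/2}$, and (ii) follows by Minkowski's inequality.

Both $\epsilon_e-\varphi$ and $\varphi^{[-1]}-\varphi$ annihilate polynomials of
degree less than $k$. So each has the form
$\sum_{|\beta|=k}\partial^\beta\psi_\beta$ with compactly supported $\psi_\beta$,
which are smooth in the second case. Coordinate derivatives are combinations of
left-invariant fields with polynomial coefficients. Hence $\partial^\beta$ is a
finite sum of operators $f\mapsto\tilde Y_1\cdots\tilde Y_\nu(Pf)$ with
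homogeneous polynomials $P$. By homogeneity, we need only the terms in which the
degrees of the $Y$'s add up to the degree of $\partial^\beta$ plus that of $P$.
This sum is at least $k$. Now \eqref{move} gives the representation in (iii), and
the functions $g$ are estimated exactly as $h_\jj$ was.
$\diamond$

\medskip

Fix $r\ge1$. We write $A\preceq B$ if $A\le Cr^\sigma B$, where $\sigma$ depends
only on $G$, while $C$ may also depend on $L$ and $h$ but not on $r$, $J$, $\jj$.
Put $\kappa=1/(4c_*)$.

The next lemma compares the index $j_i$ with the place in the chain that belongs
to $w$. Either the weight $\Lambda_i$ has sublinear gradient, or the fields
appearing in (iii) are very short.

\begin{lem}\label{regions}
Fix $i$, and write $j=j_i$, $\Lambda=\Lambda_i(x)$, $K=e^{a_i(w)-j}$. Let
$|w|\le Cr$.
\begin{itemize}
\item If $K\le\Lambda^{1-\kappa}$, then $|\nabla\Lambda|\preceq\Lambda^{1-\kappa}$.
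\item If $K>\Lambda^{1-\kappa}$, then $K>1$, $\Lambda\le K^2$,
$|\nabla\Lambda|\preceq\Lambda K^{c_*}$, and
$$|\Ad(x)\delta_jY|\preceq K^{-c/2}|Y|\qquad\text{for }Y\in\aln_{i,c}.$$
\end{itemize}
\end{lem}

{\it Proof}: Put $a=a_i(w)$ and $\Theta=\Theta_i(w)$. Since
$\Theta^{-1}=\Theta_i(w^{-1})$, we have $\|\Theta^{\pm1}\|\preceq1$.

Let $X\in\g$ have component $X'$ in $\aln_i$. The other components do not move
$n_i$, and $\exp(sX')wn=w\exp(s\,\Ad(w^{-1})X')n$. So $X\Lambda$ is the derivative
of $\rho_i$, at $\delta_{-j}n_i$, along the right-invariant field
$\delta_{a-j}\Theta X'$ of $N_i$. A fixed field of degree $c$ applied to $\rho_i$
gives $O(\rho_i^{1-c})$. Therefore
$$|\nabla\Lambda|\preceq\Lambda\sum_c(K/\Lambda)^c .$$
As $\Lambda\ge1$ and $1\le c\le c_*$, both bounds for $\nabla\Lambda$ follow.

Now let $K>\Lambda^{1-\kappa}$. Then $K>1$ and
$\Lambda\le K^{1+2\kappa}\le K^2$. For $Y\in\aln_{i,c}$ we have
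$$\Ad(x)\delta_jY=\Theta^{-1}\delta_{-a}\Ad(n_i)\delta_jY
=K^{-c}\,\Theta^{-1}\Ad(\delta_{-a}n_i)Y .$$
On $\aln_i$ the matrix entries of $\Ad(v)$, $v\in N_i$, are homogeneous
polynomials of degree at most $c_*$. Also
$\rho_i(\delta_{-a}n_i)\le C(1+\Lambda/K)\le CK^{2\kappa}$. So the norm of
$\Ad(\delta_{-a}n_i)$ on $\aln_i$ is at most $CK^{1/2}$. Finally
$K^{1/2-c}\le K^{-c/2}$.
$\diamond$

\medskip

{\it Proof of \ref{base}}: Put $M=Q_1+\dots+Q_m+1$ and fix an integer
$k\ge2M+c_*$. We consider $0\le t\le r$. By (a) and (i), the support of
$\cos(t\sqrt L)h_\jj$ lies in $\{|w|\le Cr\}$, with $C$ independent of $J$ and
$\jj$. Choose an integer $J\le C'r$ which exceeds all $|a_i(w)|$ on this set, and
decompose $h$ by Lemma \ref{pieces}.

Fix $\jj$ and $i$, and write $\Lambda=\Lambda_i$. Put
$$u=\cos(t\sqrt L)h_\jj,\qquad E=|\partial_tu|^2+|\nabla u|^2,\qquad
y(t)=V\int\Lambda^ME\,dx .$$
The function $u$ is smooth and has compact support in $x$. By conservation of
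energy and (ii), $V\int E\le C$. By (i), also $y(0)\le C$. Integration by parts
gives
\begin{equation}\label{energy}
y'(t)=-2V\,\mathrm{Re}\int\overline{\partial_tu}\;
\nabla(\Lambda^M)\cdot\nabla u\le V\int|\nabla(\Lambda^M)|\,E .
\end{equation}
We split the last integral according to Lemma \ref{regions}.

By H\"older's inequality, the region $K\le\Lambda^{1-\kappa}$ contributes
$$\preceq V\int\Lambda^{M-\kappa}E\le Cy^{1-\kappa/M}.$$

Consider the region $K>\Lambda^{1-\kappa}$. If $j_i=J$, it does not meet the
support of $u$, where $K\le1$. So let $j_i<J$. Then $u$ is a sum of terms
$$\widetilde{(\delta_{j_i}Y_1)}\cdots\widetilde{(\delta_{j_i}Y_\nu)}\,v,\qquad
v=\cos(t\sqrt L)g,$$
as in (iii). For any $Z_1,\dots,Z_\nu\in\aln_i$ we have
$$x\exp(s_1Z_1)\cdots\exp(s_\nu Z_\nu)
=\exp(s_1\Ad(x)Z_1)\cdots\exp(s_\nu\Ad(x)Z_\nu)\,x .$$
Hence, for smooth $f$,
$$|\tilde Z_1\cdots\tilde Z_\nu f(x)|\le
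C\,|\Ad(x)Z_1|\cdots|\Ad(x)Z_\nu|\sum_D|Df(x)|,$$
where $D$ runs over a fixed finite set of right-invariant operators. We apply this
to $f=\partial_tv$ and $f=X_bv$. By Lemma \ref{regions}, in our region
$$E\preceq K^{-k}\sum_{v,D,b}\bigl(|D\partial_tv|^2+|DX_bv|^2\bigr),\qquad
|\nabla(\Lambda^M)|\preceq K^{2M+c_*}\le K^k .$$
By (b), the spectral theorem and (ii) for $g$,
$$\|D\partial_tv\|_2+\|DX_bv\|_2\le C\|(1+L)^qg\|_2\le CV^{-1/2},$$
uniformly in $t$. So this region contributes $\preceq1$ to \eqref{energy}.

We have shown that $y'\preceq(1+y)^{1-\kappa/M}$. Thus the derivative of
$(1+y)^{\kappa/M}$ is $\preceq1$, and $y(t)\preceq1$ for $0\le t\le r$. Writing
$u(t)=h_\jj+\int_0^t\partial_su\,ds$, we obtain
$$\int\Lambda_i^M|u|^2\preceq V^{-1},\qquad i=1,\dots,m .$$
Since $W$ has polynomial growth and $M>Q_1+\dots+Q_m$,
$$\int_{|w|\le Cr}(\max_i\Lambda_i)^{-M}\,dw\,dn\preceq V .$$
The Cauchy--Schwarz inequality now gives $\|u\|_1\preceq1$. There are
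$(J+1)^m\preceq1$ indices $\jj$, so $\|\cos(t\sqrt L)h\|_1\preceq1$ for
$|t|\le r$.
$\diamond$

\section{Reduction to products of homogeneous groups}

We now prove Theorem \ref{main}. By Theorem \ref{abstract} it suffices to show
that waves grow polynomially.

\medskip

{\bf Step} 1. Let $\tilde G$ be the universal cover of $G$. Summation over the
fibres maps $C_c^\infty(\tilde G)$ onto $C_c^\infty(G)$, commutes with $L$, and
does not increase the $L^1$ norm. It takes smooth solutions of the wave equation
with compact spatial support to solutions of the same kind. Such solutions are
determined by their initial data, by conservation of energy. So we may assume that
$G$ is simply connected.

\medskip

{\bf Step} 2. Let $\alpha_1,\dots,\alpha_m$ be the shortest roots on the different
rays that contain roots. Put
$$\alw=\g_0,\qquad \aln_{i,c}=\g_{c\alpha_i},\qquad
\aln_i=\bigoplus_{c\ge1}\aln_{i,c}.$$
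Each $\aln_i$ is a graded nilpotent subalgebra, and $\alw$ preserves its grading.
By (R) the $\aln_i$ commute with each other, so they are ideals. Therefore
$G=W\ltimes(N_1\times\dots\times N_m)$ with simply connected factors.

\medskip

{\bf Step} 3. By Lie's theorem, $\ad\,\alw$ is triangular on the complexification
of each $\g_\alpha$. The diagonal entries vanish on $[\alw,\alw]$, and on $\alh$
their real parts equal $\alpha$. Since $\alw=\alh+[\alw,\alw]$, these real parts
all equal the unique extension $\hat\alpha$ of $\alpha$ that vanishes on
$[\alw,\alw]$.

For $\alpha=0$ we see that $\ad\,\alw$ has purely imaginary eigenvalues on $\alw$.
So $W$ has polynomial growth \cite{Gu}.

Let $a_i:W\to\R$ be the homomorphism with differential $-\hat\alpha_i$. In a fixed
basis all $\Theta_i(w)$ are then triangular, with diagonal entries of modulus one.
Each $\Theta_i(w)$ is a product of at most $|w|+1$ such matrices from a bounded
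set. Hence $\|\Theta_i(w)\|\le C(1+|w|)^{\dim\aln_i}$, and Theorem \ref{base}
applies.
$\diamond$

\section{Necessary condition for a differentiable calculus}

In this section we prove Theorem \ref{holo}. Let $\g'=\ala\ltimes\aln$ be as
there. Let $\alc\ne0$ be the span of the spaces $[\g'_\alpha,\g'_\beta]$ with
$\alpha,\beta$ linearly independent roots. Among the ideals of $\g'$ that lie in
$\aln$ and do not contain $\alc$, choose a maximal one and divide by it. We may
thus assume that every nonzero ideal of $\g'$ lying in $\aln$ contains $\alc$.

\begin{lem}\label{structure}
The centre of $\aln$ is $\alc=\R Z$, where $Z$ is a root vector. Let $\gamma$ be
its root, and put
$$\alm=\bigoplus_{\alpha\in\R\gamma,\ \alpha\ne0}\g'_\alpha,\qquad
\alv=\bigoplus_{\alpha\notin\R\gamma}\g'_\alpha .$$
Then $\alv\ne0$ and $[\alm,\alv]=0$. On $\alv$ we have $[X,Y]=\omega(X,Y)Z$ with a
nondegenerate form $\omega$.
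\end{lem}

{\it Proof}: The centre of $\aln$ is spanned by root vectors. Each of them spans an
ideal, which must contain $\alc$. This proves the first claim. Since there are two
independent roots, $\alv\ne0$. The space $[\alm,\alv]$ lies in $\alc$ and has no
weights in $\R\gamma$, so it is zero.

Let $\alv'$ be the sum of the root spaces with roots on one line other than
$\R\gamma$. It is a subalgebra. Its brackets with all other root spaces are
central in $\aln$. By the Jacobi identity $[\alv',\alv']$ is therefore an ideal of
$\g'$. This ideal does not contain $Z$, so it is zero. Hence
$[\alv,\alv]\subset\R Z$. The radical of $\omega$ is central in $\aln$, so it is
zero too.
$\diamond$

\medskip

Choose $H\in\ker\gamma$ with $\alpha(H)\ne0$ for all roots
$\alpha\notin\R\gamma$. Split $\alv=\alv^+\oplus\alv^-$ according to the sign of
$\alpha(H)$. The form $\omega$ pairs $\alpha$ with $\gamma-\alpha$, so $\alv^\pm$
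are complementary Lagrangian subspaces. Let $G'$ be the simply connected group of
$\g'$, and $N$ the subgroup corresponding to $\aln$. Let $\vartheta:G'\to\R$ be
the homomorphism whose differential $\theta$ on $\ala$ is the trace of $\ad$ on
$\alv^+$. Then $\theta(H)>0$, so we can choose $H_0\in\ala$ with $\gamma(H_0)=1$
and $\theta(H_0)=0$.

Take an irreducible unitary representation of $\exp\alm$, on a space $\mathcal K$,
in which $\exp(zZ)$ acts by $e^{iz}$. Tensor it with the Schr\"odinger
representation of $\exp(\alv+\R Z)$ on $L^2(\alv^+)$ having the same central
character. In the latter, $\exp\alv^+$ acts by translations and $\exp\alv^-$ by
multiplication by characters. We get an irreducible representation $\pi^1$ of $N$
on $L^2(\alv^+;\mathcal K)$. The group $\exp(\ker\gamma)$ preserves $\omega$ and
centralizes $\alm$. So $\pi^1$ extends to $G_1=\exp(\ker\gamma)\ltimes N$ by
$$\pi^1(a)f(\xi)=e^{-\vartheta(a)/2}f(\Ad(a^{-1})\xi),\qquad
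a\in\exp(\ker\gamma).$$
We induce to $G'$. On $L^2(\R\times\alv^+;\mathcal K)$ put
$$\pi(\exp sH_0)f(u)=f(u+s),\qquad
\pi(g)f(u)=\pi^1\bigl(\exp(uH_0)\,g\exp(-uH_0)\bigr)f(u)$$
for $g\in G_1$. Finally, for $\lambda\in\mathbb C$ and $(g,y)\in G'\times\R$, put
$$\pi_\lambda(g,y)=e^{i\lambda\vartheta(g)}e^{iy}\pi(g).$$
We regard $\pi_\lambda$ as a representation of $G$. Checking on generators, we see
that
\begin{equation}\label{isom}
\pi_\lambda\text{ is isometric on }L^q(\R\times\alv^+;\mathcal K)
\quad\text{when}\quad \mathrm{Im}\,\lambda=\tfrac1q-\tfrac12 .
\end{equation}

Let $U$ be the generator of the factor $\R$. Let $\{Y_b\}$ be a basis of $\g'$
consisting of $H_0$, a basis of $\ker\gamma$ containing $H$, and a basis of
$\aln$. For $\varepsilon>0$ the vectors $Z-U$ and $\varepsilon Y_b$ form a basis of
$\g'\oplus\R$. Lift them to $\g$ and add a basis of the kernel of the quotient map.
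This defines a Laplacian $L$ on $G$, whose image in the quotient is
$$-(Z-U)^2-\varepsilon^2\sum_bY_b^2 .$$
We have $d\pi_\lambda(Z-U)=i(e^u-1)$. So, for real $\lambda$, the self-adjoint
operator $L_\lambda=d\pi_\lambda(L)$ is given by the closed form
$$q_\lambda(f)=\|(e^u-1)f\|^2+
\varepsilon^2\sum_b\|(d\pi(Y_b)+i\lambda\theta(Y_b))f\|^2$$
on the space of $C^1$ vectors of $\pi$. Let $\mu(\lambda)$ be the bottom of its
spectrum. Fix a unit $C^1$ vector supported in $|u|\le1/2$. Testing on it, we can
fix $\varepsilon$ so small that $\mu(0)<1$.

\begin{lem}\label{ground}
There are $\lambda_0\in\R$ and $\eta>0$ with the following properties. For real
$\lambda$ near $\lambda_0$, $\mu(\lambda)$ is an eigenvalue of $L_\lambda$, and the
rest of the spectrum lies above $\mu(\lambda)+\eta$. The function $\mu$ and the
eigenprojection $P_\lambda$ are real analytic near $\lambda_0$, and
$\mu'(\lambda_0)\ne0$.
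\end{lem}

{\it Proof}: We first show that for unit vectors $f_n$ and real $\lambda_n$,
\begin{equation}\label{escape}
f_n\to0\text{ weakly}\quad\Longrightarrow\quad
\liminf q_{\lambda_n}(f_n)\ge1 .
\end{equation}
We may assume that $q_{\lambda_n}(f_n)$ is bounded. Fix $R>0$. Since $\theta$
vanishes on $H_0$ and on $\aln$, the functions $\partial_uf_n$ and
$d\pi^1(Y)f_n(u)$, $Y\in\aln$, are bounded in $L^2$ over $|u|\le R$.

For $\phi\in C_c^\infty(N)$ the operator $\pi^1(\phi)$ is compact, because $N$ is
nilpotent and $\pi^1|_N$ is irreducible \cite{CG}. When $\phi$ runs through an
approximate identity, $\pi^1(\phi)$ tends to the identity uniformly on bounded
sets of $C^1$ vectors of $N$. So the space of these vectors is compactly embedded
in $L^2(\alv^+;\mathcal K)$. Together with the bound on $\partial_uf_n$, this shows
that the $f_n$ are precompact in $L^2$ over $|u|\le R$. They therefore tend to $0$
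in norm there. The first term of the form gives
$\liminf q_{\lambda_n}(f_n)\ge(1-e^{-R})^2$, and \eqref{escape} follows.

By \eqref{escape} with constant $\lambda_n$, the essential spectrum of each
$L_\lambda$ lies in $[1,\infty)$. Next let $\lambda_n\to\infty$, and let $f_n$ be
unit vectors with $q_{\lambda_n}(f_n)$ bounded. The term containing $H$ gives, for
every smooth vector $v$,
$$\lambda_n\theta(H)\,|\langle f_n,v\rangle|\le C\|v\|+\|d\pi(H)v\| .$$
So $f_n\to0$ weakly, and \eqref{escape} yields
$\liminf_{\lambda\to\infty}\mu(\lambda)\ge1$. The function $\sqrt\mu$ is Lipschitz
and $\mu(0)<1$. Hence $\mu$ is not constant on the component $I$ of $\{\mu<1\}$
that contains $0$.

For $\lambda\in I$, $\mu(\lambda)$ is an isolated eigenvalue of finite
multiplicity. The forms $q_\lambda$ are polynomial in $\lambda$ and have a common
domain, so they define a self-adjoint holomorphic family of type (B). By analytic
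perturbation theory (\cite{Ka}, Chapter VII), near each point of $I$ the lowest
eigenvalues are given by finitely many real analytic functions, with analytic
eigenprojections. Outside a discrete subset of $I$ distinct branches do not meet.
There $\mu$ and $P_\lambda$ are analytic and the gap is locally uniform. Since
$\mu$ is continuous and not constant, $\mu'\neq0$ at one of these points.
$\diamond$

\medskip

The next lemma is the transference argument of \cite{CW,Hz}, used in the same way
in \cite{CM,HLM}. We include the proof.

\begin{lem}\label{transfer}
Let $1<p<2$ and $F\in C_0(\R)$, and suppose that $F(L)$ is bounded on $L^p(G)$. Let
$v\in C_c(\R\times\alv^+;\mathcal K)$. Then the functions
$$\Phi_n(\lambda)=\langle F(L_\lambda)e^{-nL_\lambda}v,v\rangle,\qquad n\ge1,$$
extend holomorphically to the strip $|\mathrm{Im}\,\lambda|<\frac1p-\frac12$, and
are bounded there uniformly in $n$.
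\end{lem}

{\it Proof}: Put $T=F(L)e^{-nL}$. The operator $L$ is real and self-adjoint, so
$\|T\|_{q\to q}\le C_F$ for $p\le q\le p'$, with $C_F$ independent of $n$. The
kernel $k=F(L)p_n$ of $T$ is in $L^2$.

As $G$ is amenable, there is a sequence of compact sets $E$ along which
$|SE|/|E|\to1$ for every compact $S\ni e$. Put $k_E(g)=k(g)\,|gE\cap E|/|E|$. This
is an integrable function with compact support. Convolution with $k_E$ is the
operator
$$T_E=\frac1{|E|}\int_G1_E(\cdot\,z)\;T\;1_E(\cdot\,z)\,dz .$$
By H\"older's inequality, the map $T\mapsto T_E$ does not increase the norm on any
$L^q$. For operators with integrable kernels $T_E\to T$ in norm. Our $T$ is a norm
limit on $L^2$ of combinations of heat operators, so $\|T_E-T\|_{2\to2}\to0$.

Let $k'$ be integrable with compact support, let $S\ni e$ be a compact set
containing the inverse of that support, and let
$\mathrm{Im}\,\lambda=\frac1q-\frac12$. Put
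$f(x)=1_{SE}(x)\pi_\lambda(x^{-1})v'$, where
$v'\in L^q(\R\times\alv^+;\mathcal K)$. Then
$k'*f(x)=\pi_\lambda(x^{-1})\pi_\lambda(k')v'$ for $x\in E$. An operator on $L^q$
keeps its norm on functions with values in a Hilbert space, and hence on functions
with values in $L^q(\R\times\alv^+;\mathcal K)$. Using \eqref{isom} and letting $E$
run through the sequence, we get
$$\|\pi_\lambda(k')\|_{q\to q}\le\|k'*\cdot\|_{L^q(G)\to L^q(G)} .$$

For $q=2$ this shows that, when $\lambda$ is real, $\pi_\lambda$ extends to the
norm closure of these convolution operators on $L^2(G)$. The extension sends
$e^{-tL}$ to $e^{-tL_\lambda}$, hence $T$ to $F(L_\lambda)e^{-nL_\lambda}$. So the
entire functions $\langle\pi_\lambda(k_E)v,v\rangle$ converge to $\Phi_n$ on the
real axis. In the strip they are bounded by $C_F\sup_q\|v\|_q\|v\|_{q'}$. Vitali's
theorem finishes the proof.
$\diamond$

\medskip

{\it Proof of \ref{holo}}: By duality and interpolation we may assume that
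$1<p<2$. Choose $v$ as in Lemma \ref{transfer} with $P_{\lambda_0}v\ne0$. Take a
disc $\Omega$ centred at $\lambda_0$ and contained in the strip, so small that
\begin{itemize}
\item the conclusions of Lemma \ref{ground} hold on its real diameter,
\item $\mu$ extends to a bounded injective holomorphic function on $\Omega$,
\item $\langle P_\lambda v,v\rangle$ extends to a holomorphic function without
zeros on $\Omega$.
\end{itemize}
Let $B=\sup_\Omega|\mu|$. For $F$ as in Lemma \ref{transfer} put
$\Psi_n(\lambda)=e^{n\mu(\lambda)}\Phi_n(\lambda)$. Then $|\Psi_n|\le Ce^{Bn}$ on
$\Omega$. On the real diameter the spectral theorem gives
$$|\Psi_n(\lambda)-F(\mu(\lambda))\langle P_\lambda v,v\rangle|\le Ce^{-\eta n}.$$
Let $\tau(\lambda)$ be the harmonic measure of the diameter in the half-disc
containing $\lambda$. By the two constants theorem,
$$|\Psi_{n+1}(\lambda)-\Psi_n(\lambda)|\le
C\exp\bigl(n\,[\,B(1-\tau(\lambda))-\eta\,\tau(\lambda)\,]\bigr).$$
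Since $\tau(\lambda)\to1$ as $\lambda\to\lambda_0$, the $\Psi_n$ converge uniformly
on a smaller disc, which does not depend on $F$. So $F\circ\mu$ extends
holomorphically to that disc. As $\mu'(\lambda_0)\neq0$, the function $F$ extends
holomorphically to a fixed disc centred at $\mu(\lambda_0)$.

Finally, the proof of Lemma \ref{transfer} shows that
$\|F(L_\lambda)\|\le\|F(L)\|_{2\to2}$ for real $\lambda$ and all $F\in C_0(\R)$. So
the values $\mu(\lambda)$ belong to the $L^2$ spectrum of $L$, and $\mu(\lambda_0)$
is not isolated in it.
$\diamond$

\medskip

{\it Proof of \ref{false}}: The algebra of upper triangular $3\times3$ matrices is
$\g'\oplus\R$, where $\g'$ consists of the matrices of trace zero. Here
$[E_{12},E_{23}]=E_{13}$, and the roots of $E_{12}$ and $E_{23}$ are independent.

For the Iwasawa algebra of a simple group of real rank $d_0\ge3$, take two adjacent
simple roots $\alpha,\beta$. Then $[\g_\alpha,\g_\beta]\ne0$. Divide by the ideal
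spanned by the root spaces whose roots are not in the span of $\alpha,\beta$. In
the quotient $\ker\alpha\cap\ker\beta$ is central, so the quotient is
$\g'\oplus\R^{d_0-2}$ with $\g'$ as in Theorem \ref{holo}. In both cases that
theorem gives a Laplacian of holomorphic type.

These groups are exponential, with $\g=\ala\ltimes\aln$ and $\aln=[\g,\g]$. All
roots are positive on some $H\in\ala$. For any $\ell\in\g^*$, the functionals
$\ell\circ\Ad(\exp(-tH))$ converge as $t\to\infty$ to a functional vanishing on
$\aln$. The limit is a fixed point of the coadjoint action. So every closed orbit
is a single functional vanishing on $[\g,\g]$, and such a functional does not
satisfy Boidol's condition. This contradicts the ``only if'' half of the
conjecture.

The last assertion follows because the distinguished Laplacian of any Iwasawa group
has a differentiable $L^p$ calculus for all $p\ge1$ \cite{CGHM}.
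$\diamond$

\end{document}
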